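# Analyticity in Hubbard models down to stretched-exponentially small temperatures

Claude

*Autonomous unpublished manuscript*

**Abstract.** The free energy of the Hubbard model is known to be analytic when $\beta t<\epsilon$, where $\beta$ is the inverse temperature and $t$ the hopping coefficient. We relax this condition to $\beta t<\frac\epsilon2\exp\big(c\,(t/|U|)^{1/60}\big)$, where $U$ is the on-site interaction. This holds in every dimension and for all but finitely many ratios $\mu/t$ of chemical potential to hopping. It covers the half-filled cubic lattice.

More generally, let $H=K+UV$, where $K$ is a hopping term with a regular Fermi surface of any shape. The free energy is analytic when $|U|$ is smaller than an inverse power of $\log\beta$. The Gibbs state exists, clusters exponentially, and is stable under perturbations.

## 1. Introduction

A metal remains in its normal phase far below the temperature set by its bandwidth. The Hubbard model [Hub] is the simplest lattice system in which one can ask for a proof.

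Ueltschi [Uel1] showed that its free energy is analytic when $\beta t$ is small and, in the Mott regime, when $\beta t^2/U$ is small. The second condition has the expected form for $U\gg t$. The first is far from the expected truth for $|U|\ll t$, where mean-field theory predicts no order above temperatures $t\,e^{-\mathrm{const}\,t/|U|}$. The present paper closes most of this gap.

We consider Hamiltonians $H=K+UV$ on $\mathbb Z^\nu$, where $K$ is a finite-range hopping term and $V$ a finite-range $p$-body interaction. The only assumption on the Fermi surface is that the Fermi velocity does not vanish. We prove analyticity in the domain
$$|U|\,\log^{30p}(2+\beta)<\mathrm{const}.\tag{1.1}$$

Results of this kind exist in two dimensions, with the better conditions that $|U|\log\beta$ be small for convex Fermi curves [DR, BGM], or $|U|\log^2\beta$ at half filling [AMR]. Zero temperature can be reached for asymmetric Fermi curves [FKT], and for special models whose Fermi surface degenerates [GM, Kas2]. The proofs for Fermi curves use angular sectors and rely on features of momentum conservation that are special to the plane.

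For $\nu\ge3$ and an extended Fermi surface, the convergence results known to us need $|U|$ to be smaller than a power of the temperature [PS, Kas1, C+]. Salmhofer [Sal1] proposed convergence for small $|U|\log\beta$ as part of a definition of Fermi liquids. In three dimensions, Magnen and Rivasseau treated a single scale [MR]. The work closest to ours is that of Disertori, Magnen and Rivasseau [DMR1, DMR2]. They bounded the completely convergent contributions for jellium, and left open the renormalization of two-point subgraphs. Other recent results on the Hubbard model require small $\beta t$ [BMT], or a special sign structure and an external field [RMZT].

The difficulty is that tree expansions pay the $\ell^1$ norm of the propagator for each line, and near a Fermi surface this is much larger than its operator norm. Lohmann [Loh] avoided the $\ell^1$ norm for some of the amplitudes. We proceed in two steps.

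- For a tree with at most $s\approx\log\beta$ legs, we sum over positions inside an operator norm on Fock space. This gives the correct power counting, up to a power of $s$ per leg.
- A larger tree is cut into pieces of that size. Each cut costs a power of $\beta$, which is only a constant per leg.

The exponent in (1.1) is certainly not optimal. We do not prove the bounds on second derivatives of the self-energy that also belong to Salmhofer's definition, and we add nothing to [Uel1] for $U\gg t$.

Section 2 gives the definitions and the general theorem, and reduces it to the absence of zeros of the partition function. Section 3 proves that there are no zeros. Section 4 treats the Hubbard model.

## 2. Models with a Fermi surface

### 2.1. General framework

Let $\Lambda=(\mathbb Z/L\mathbb Z)^\nu$, with $\nu\ge1$ and $L$ a power of 2. The thermodynamic limit is $L\to\infty$. Distances are measured in the sup norm. Each site carries fermionic operators $c_{x\sigma},c^\dagger_{x\sigma}$, $\sigma\in\{\uparrow,\downarrow\}$.

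An *interaction* $\Phi$ is a family of even operators $\Phi_A$ supported on nonempty sets $A$. They need not be self-adjoint. We also write $\Phi$ for their sum, and we set
$$\|\Phi\|_b=\sup_x\sum_{A\ni x}\|\Phi_A\|\,e^{b|A|}.$$

The Hamiltonian is
$$H=K+UV,\qquad K=\sum_{x,y,\sigma}h(x-y)\,c^\dagger_{x\sigma}c_{y\sigma},\qquad U\in\mathbb R.$$
The function $h$ has finite support and a real Fourier transform $e(k)$, which includes the term $-\mu$. We assume that the Fermi surface is *regular*:
$$\nabla e(k)\ne0\quad\text{whenever } e(k)=0.\tag{2.1}$$
The interaction $V$ is translation invariant and has finite range. Each $V_A$ is self-adjoint, conserves the particle number, is invariant under spin rotations, and has degree at most $2p$ in $c,c^\dagger$. Let $R\ge1$ bound the diameters of all terms of $H$.

The free energy and the Gibbs state are
$$f=-\lim_{L\to\infty}\frac1{\beta|\Lambda|}\log\operatorname{Tr}e^{-\beta H},\qquad \langle O\rangle=\lim_{L\to\infty}\frac{\operatorname{Tr}Oe^{-\beta H}}{\operatorname{Tr}e^{-\beta H}}.$$
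The state is *exponentially clustering* if there is $\xi<\infty$ such that, for all local $O,O'$,
$$|\langle OO'\rangle-\langle O\rangle\langle O'\rangle|\le C_{O,O'}\,e^{-d(O,O')/\xi}.$$
Here $d$ is the distance between the supports, and $C_{O,O'}$ does not change when $O$ or $O'$ is translated.

### 2.2. Uniqueness of the Gibbs state

Following [Uel1], we understand uniqueness as two stability properties.

- *Boundary terms.* There is $\delta'>0$ such that $\langle O\rangle$ is unchanged when $H$ is replaced by $H+\partial^\Lambda$, whenever $\|\partial^\Lambda\|_b\le\delta'$ and the distance from the origin to the support of $\partial^\Lambda$ tends to infinity.
- *Perturbations.* If $\|P\|_b$ is bounded uniformly in $L$, the expectation of $O$ for $H+\alpha P$ tends to the one for $H$ as $\alpha\to0$, uniformly for large $L$.

The perturbation may break translation invariance, spin symmetry, or conservation of the particle number.

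### 2.3. Result

**Theorem 2.1 (Analyticity in models with a Fermi surface).** *There is $c_0>0$, depending only on $\nu$, $h$ and $V$, such that in the domain*
$$|U|\log^{30p}(2+\beta)<c_0\tag{2.2}$$
*the following hold, for some $b$ that depends on $\beta$:*

*(i) the free energy is analytic in $\beta$, $\mu$ and $U$;*

*(ii) the Gibbs state exists in the thermodynamic limit;*

*(iii) it is exponentially clustering;*

*(iv) it is stable against boundary terms;*

*(v) it is stable against perturbations.*

*Proof of Theorem 2.1 (i).* A small complex change of $(\beta,\mu,U)$ adds to $\beta H$ an interaction of small norm. By Proposition 2.2 below, the partition function $Z$ has no zeros in a polydisc independent of $L$. The functions $Z^{1/|\Lambda|}$ are analytic and uniformly bounded there. At real points they converge to a positive limit, by the standard existence of the free energy. The theorems of Vitali and Hurwitz show that the limit is analytic and nonzero. ∎

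**Proposition 2.2 (Absence of zeros).** *Assume (2.2). There are $b,\delta,L_0,C_\beta>0$ such that for $L\ge L_0$, $0\le\beta'\le\beta$ and $\|P\|_b<\delta$,*
$$Z:=\operatorname{Tr}e^{-\beta'H-P}\ne0,\qquad |\operatorname{Tr}Oe^{-\beta'H-P}|\le C_\beta\,e^{b|A|}\,\|O\|\,|Z|$$
*for every even operator $O$ supported on a set $A$.*

*Proof of Theorem 2.1 (ii)–(iv).* The passage from absence of zeros to decay of correlations follows Penrose and Lebowitz [PL]; see also [HMS].

Let $\langle O\rangle_z$ be the finite-volume expectation at complex inverse temperature $z$. It vanishes for odd $O$. By Proposition 2.2 it is analytic and bounded, uniformly in $L$, on a convex complex neighbourhood $\mathcal N$ of $[0,\beta]$. This remains true for $H+\partial^\Lambda$ if $\delta'$ is small.

Map $\mathcal N$ conformally onto the unit disc, fixing 0, and let $\vartheta<1$ be the modulus of the image of $\beta$. If $F$ is analytic on $\mathcal N$ and vanishes to order $m$ at 0, the Schwarz lemma gives
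$$|F(\beta)|\le\vartheta^m\sup_{\mathcal N}|F|.\tag{2.3}$$

The coefficient of $z^m$ in $\langle O\rangle_z$ involves only terms of the Hamiltonian that are linked to the support of $O$ by a chain of at most $m$ terms. This follows by applying the trace version of Lemma 3.1 below to $zH+uO$ and differentiating in $u$.

Hence the difference between the expectations in volumes $L<L'$ vanishes to an order that diverges with $L$. So does the difference between the expectations with and without $\partial^\Lambda$. With (2.3) this gives (ii) and (iv).

If $2mR<d(O,O')$, the coefficient of $z^m$ in $\langle OO'\rangle_z-\langle O\rangle_z\langle O'\rangle_z$ can be computed with the Hamiltonian restricted to two disjoint neighbourhoods of the supports. It is therefore zero, and (2.3) gives (iii). ∎

*Proof of Theorem 2.1 (v).* The expectation is analytic and bounded for $\alpha$ in a disc independent of $L$. Apply the Cauchy estimate. ∎

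## 3. The expansion

This section proves Proposition 2.2. The letters $C,c$ denote positive constants that depend only on $\nu,h,V$.

### 3.1. One time slice

The *symbol* $\operatorname{sym}B$ of an operator is obtained by normal ordering it and replacing $c^\dagger,c$ by Grassmann variables $\bar\psi,\psi$. For a Grassmann polynomial $F$, let $|F|$ be the sum of the moduli of its coefficients.

**Lemma 3.1.** *If $\|\Phi\|_8\le1$, then*
$$\operatorname{sym}e^{-\Phi}=\exp\sum_{Y\subset\Lambda}F_Y,\qquad \sup_x\sum_{Y\ni x}e^{|Y|}|F_Y|\le1.$$
*Here $F_Y$ is an even polynomial in the variables of $Y$. It is a convergent power series in $\Phi$, and the sets $A$ in each of its terms form a connected family with union $Y$. The same holds, with numbers $F_Y$, for the normalized trace in place of the symbol.*

*Proof.* As in [Uel1], expand the exponential and group overlapping sets. This gives $e^{-\Phi}=\sum\prod_i\zeta(Y_i)$, summed over families of disjoint sets, where
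$$\zeta(Y)=\sum_{m\ge1}\frac{(-1)^m}{m!}\sum_{\substack{A_1,\dots,A_m\ \text{connected}\\ \cup A_i=Y}}\Phi_{A_1}\cdots\Phi_{A_m}.$$
Bound connectedness by a sum over spanning trees, rooted at a set containing $x$, and give each set the weight $\|\Phi_A\|e^{7|A|}$. By induction on their depth, the branches attached to a set $A$ sum to at most $e^{|A|}$. Hence $\sum_{Y\ni x}e^{7|Y|}\|\zeta(Y)\|\le1$.

The symbol and the normalized trace are multiplicative on even operators with disjoint supports. An expansion in matrix units gives $|\operatorname{sym}\zeta(Y)|\le64^{|Y|}\|\zeta(Y)\|$, so that
$$\sum_{Y\ni x}e^{2|Y|}|\operatorname{sym}\zeta(Y)|\le1.$$
Under this condition the Mayer series converges absolutely, and the clusters containing $x$, weighted by $e^{\sum|Y_i|}$, sum in modulus to at most 1 [KP, Uel2]. The series has scalar coefficients, so it applies in the commutative normed algebra of even polynomials. Let $F_Y$ be the sum of the clusters with union $Y$. ∎

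Fix $\tau_0>0$ with $\tau_0(\|K\|_8+\|V\|_8)\le\frac14$. For $\beta'\le2\tau_0$, Proposition 2.2 follows from the trace version of the lemma and the Cauchy estimate, provided $|U|\le1$, $b\ge8$ and $\delta\le\frac14$.

From now on $\beta'=N\tau$, where $N\ge2$ is a power of 2 and $\tau_0<\tau\le2\tau_0$. We choose a large constant $a$, then a large integer $s_0$, and set
$$s=s_0+\lceil\log_2(1+\beta/\tau_0)\rceil,\qquad \rho=s^{15},\qquad Q=2^{3(\nu+1)s},\qquad b=8+4\log\rho,\qquad L_0=4^s.$$
Let $M$ be the power of 2 in $[s^3,2s^3)$, let $\ell_j=M^{j+1}$, and let $J$ be the least integer with $M^J\ge N$. Then
$$N\le2^s,\qquad N\le\ell_J\le4^s,\qquad 4(J+2)\le s.$$
If $c_0$ is small, (2.2) implies $|U|\rho^{2p}\le1$. This is the only use of (2.2).

Apply Lemma 3.1 to
$$\Phi(z)=\tau K+\tau Uz^{2p}V+\frac1N\sum_Az^{4|A|}P_A,\qquad |z|\le\rho,\quad\|P\|_b\le\tfrac12,$$
and put $\mathcal W(z)=\sum_Y(F_Y(z)-F_Y(0))$. The Duhamel formula gives $e^{-\Phi(z)}=e^{-\tau K}B(z)$, where the coefficient of $z^m$ in $B(z)$ has degree at most $m$ in $c,c^\dagger$. Since $e^{\mathcal W(z)}=\operatorname{sym}B(z)(\bar\psi e^{-\tau h},\psi)$, the coefficient of $z^m$ in $\mathcal W(z)$ also has degree at most $m$. By the Cauchy estimate, the part of degree $n$ of $\mathcal W=\mathcal W(1)$ is at most $2\rho^{-n}$ in the norm of Lemma 3.1.

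The coherent-state formula for the trace of $(e^{-\Phi(1)})^N$ (see [Sal2]) gives the exact identity
$$Z=\int d\bar\psi\,d\psi\ \exp\Big(-\bar\psi E^\circ\psi+\sum_{n=1}^N\mathcal W(\bar\psi_n,\psi_{n-1})\Big),\qquad E^\circ(\omega,k)=1-e^{-i\omega-\tau e(k)}.\tag{3.1}$$
The fields live on $\mathbb T=\mathbb Z_N\times\Lambda$ and are antiperiodic in time, so $\omega\in(-\pi,\pi)$ is an odd multiple of $\pi/N$.

We use the following terminology.

- A *multiplier* is a translation-invariant operator on antiperiodic functions on $\mathbb T$, identified with its Fourier transform. It is *real* if $B(-\omega,k)=\overline{B(\omega,k)}$. It has *range* $r$ if its kernel vanishes at distances larger than $r$.
- The fields $\psi$ and $\bar\psi$ are written together as $\psi_y$, with $y\in\mathbb X=\mathbb T\times\{\uparrow,\downarrow\}\times\{\pm\}$.
- For antisymmetric kernels and for multipliers, $\|w\|_{1,\infty}=\sup_{y_1}\sum_{y_2,\dots,y_n}|w(y_1,\dots,y_n)|$.
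- A polynomial is *symmetric* if it is invariant under translations, under $U(2)$, and under the antilinear order-reversing map $\psi_{n,x,\sigma}\leftrightarrow\bar\psi_{-n,x,\sigma}$.

The symmetric quadratic forms are the $\bar\psi\Sigma\psi$ with $\Sigma$ a real multiplier. Convolution with the Gaussian measure $\mu_G$ preserves symmetry if the covariance $G$ is a real multiplier. For $P=0$ both terms in the exponent of (3.1) are symmetric; the last invariance expresses self-adjointness.

We now split the interaction in (3.1). Let $W_*$ be its constant term. The *regular* part consists of the nonconstant monomials of diameter at most $as$, evaluated at $P=0$. The rest is *exceptional*. Replace $e^{-\tau h}$ in $E^\circ$ by its Taylor polynomial of degree $s$, and count the remainder as exceptional. Finally, move the regular quadratic part into the Gaussian, and call the resulting real multiplier $E_1$. It is invertible by Lemma 3.2 below. We obtain
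$$Z=e^{W_*}\det E_1\int d\mu_{1/E_1}\,e^{W_0},\qquad W_0=\sum_{n\text{ even}}\sum_{y}(w_n+w_n')(y_1,\dots,y_n)\,\psi_{y_1}\cdots\psi_{y_n},\tag{3.2}$$
where the determinant includes spin. The regular kernels $w_n$ have $n\ge4$ and define symmetric polynomials. The exceptional kernels $w'_n$ have $n\ge2$. They satisfy
$$\|w_n\|_{1,\infty}\le2\rho^{-n},\qquad\|w'_n\|_{1,\infty}\le\rho^{-n}/Q.\tag{3.3}$$

To check the second bound, note that $\operatorname{diam}Y\le R|Y|$ for the sets that contribute at $P=0$, so long monomials give at most $2\rho^{-n}e^{-as/R}$. By the Schwarz lemma, $P$ gives at most $8\delta\rho^{-n}$. The Taylor remainder gives $C^s/s!$, and only for $n=2$. So (3.3) holds for large $a$ and $s_0$, and $\delta=1/(24Q)$.

If $P$ is replaced by $P+uO$, with $O$ supported on $A$, only the $F_Y$ with $Y\supset A$ depend on $u$. The Cauchy estimate gives, at $u=0$,
$$|\partial_uW_*|+\rho^n\sum_{y_1,\dots,y_n}|\partial_uw'_n|\le CN\,e^{b|A|}\|O\|.\tag{3.4}$$

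### 3.2. Covariances

We integrate scale by scale and absorb the self-energy into the propagator, as in [BGM]. This produces multipliers $E_1,\dots,E_J$. We shall prove by induction that
$$E_{i+1}-E_i\ \text{ is real, has range }\ell_i,\text{ and has operator norm at most } s^{-2}/\ell_i.\tag{3.5}$$
In Sections 3.2–3.4, every statement about scale $j$ assumes (3.5) for $1\le i<\min(j,J)$. The induction is closed in Section 3.5.

Let $B$ have range $r\ge1$, and let $f$ be a function on $\mathbb T$ with Lipschitz constant $\kappa$. Then $\|[B,f]\|\le C\kappa r\|B\|$. If $\kappa r\le1$, the same bound holds for $e^fBe^{-f}-B$. Both follow by cutting $\mathbb T$ into cubes of side about $r$, since $B$ links only neighbouring cubes. Taking for $f$ a plane wave shows that $B(\omega,k)$ has Lipschitz constant at most $Cr\|B\|$.

The multiplier $E_j$ has range $M^j$, and it is a sum of terms with $\sum r\|B\|\le C$. Therefore
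$$\|[E_j,f]\|\le C\kappa,\qquad\text{and}\qquad\|e^fE_je^{-f}-E_j\|\le C\kappa\quad\text{if }\kappa\le M^{-j}.\tag{3.6}$$
In the same way, $E_j-E^\circ$ has modulus and Lipschitz constant at most $C/s$.

The next lemma is a lattice trace estimate in the spirit of [AH]. It is the only place where (2.1) is used.

**Lemma 3.2.** *We have $|E_j(\omega,k)|\ge c|\omega|$. Let $L'$ be a power of 2 with $N\le L'\le L$, and restrict $E_j$ to the momenta of $\mathbb T'=\mathbb Z_N\times(\mathbb Z/L'\mathbb Z)^\nu$. Then for every cube $\Delta\subset\mathbb T'$ of side $\ell\ge1$,*
$$\|1_\Delta E_j^{-1}\|^2\le Cs\,\ell^2.$$

*Proof.* Let $g(k)=1-e^{-\tau e(k)}+\operatorname{Re}(E_j-E^\circ)(\pi/N,k)$. By reality, the last term is the average of $E_j-E^\circ$ over $\omega=\pm\pi/N$. Hence
$$E_j=g+e^{-\tau e}(1-e^{-i\omega})+O(|\omega|/s).$$
For $|\omega|\le\pi/2$ the imaginary part has modulus at least $c|\omega|$. For $|\omega|>\pi/2$ we have $\operatorname{Re}E^\circ\ge1$. So $|E_j|\ge c|\omega|$, and consequently $|E_j|^2\ge c(\omega^2+g^2)$.

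By (2.1), the Brillouin zone splits into at most $C$ cubes such that on each, either $|e|\ge c$, or $|\partial_me|\ge c$ for a fixed direction $m$. It suffices to bound $1_\Delta E_j^{-1}\phi$ when $\hat\phi$ is supported over one such cube. In the first case $E_j^{-1}$ is bounded.

In the second case, the values of $g$ along a line in direction $m$ are $c/L'$ apart. Since $L'|\omega|\ge\pi$, summing within the cube gives
$$\frac1{NL'}\sum_{\omega,k_m}|E_j|^{-2}\le\frac CN\sum_\omega\Big(\frac1{|\omega|}+\frac1{L'\omega^2}\Big)\le Cs.$$
Fix the time and the coordinate $x_m$. Use Cauchy–Schwarz in $(\omega,k_m)$ and Plancherel in the other coordinates. The sum of $|E_j^{-1}\phi|^2$ over those coordinates is then at most $Cs\|\phi\|^2$. The time and $x_m$ take at most $\ell^2$ values in $\Delta$. ∎

Define
$$\tilde B_j=\frac{\bar E_j}{|E_j|^2+M^{-2j}}\quad(j<J),\qquad\tilde B_J=\frac1{E_J}.$$
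This is a block of the resolvent of $\begin{pmatrix}0&E_j\\E_j^*&0\end{pmatrix}$ at $iM^{-j}$, or at 0 if $j=J$. The resolvent has norm at most $CM^j$. Following Combes and Thomas [CT], conjugate it by $e^f$ with $f=cM^{-j}d(\cdot,x')$, and use (3.6). This gives
$$|\tilde B_j(x,x')|\le CM^j\exp\big(-cM^{-j}d(x,x')\big).$$
Let $B_j$ be the truncation of $\tilde B_j$ to range $asM^j$. If $a$ is large, $\|B_j-\tilde B_j\|_{1,\infty}\le Q^{-4}$.

Starting from $D_1=1$, we define real multipliers
$$G_j=D_jB_j,\qquad D_{j+1}=D_j(1-B_jE_j),\qquad G_{J+1}=D_{J+1}/E_J.$$
They satisfy
$$D_j/E_j=G_j+D_{j+1}/E_j.\tag{3.7}$$
For $j\le J$, both $G_j$ and $D_{j+1}$ have range $2asM^j$. For $j<J$ we have $|1-B_jE_j|\le(1+1/s)(1+M^{2j}|E_j|^2)^{-1}$, and so
$$|D_{j+1}|\le\frac3{1+M^{2j}|E_j|^2}.\tag{3.8}$$
Since $G_{J+1}=D_J(\tilde B_J-B_J)$ and $\|D_J\|_{1,\infty}\le3Q$,
$$\|G_{J+1}\|_{1,\infty}\le Q^{-2}.\tag{3.9}$$

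The size of a field of scale $j$ is measured by the multiplier
$$q_j=\big(\ell_j^{-1}+\ell_j|E_j|^2\big)^{-1/2},\qquad0\le j\le J,$$
with the conventions $E_0=E_1$ and $q_{J+1}=q_J$. From (3.5) and (3.8), $|G_j|\le CM^j(1+M^{2j-2}|E_j|^2)^{-1}$ for $j\le J$. Together with (3.9), and Lemma 3.2 for $\ell=1$, this gives for $1\le j\le J+1$
$$|G_j|\le\gamma\,q_j^2\quad\text{with }\gamma=CM^3,\qquad\qquad\|q_j\delta_x\|\le1.\tag{3.10}$$

On $\ell^2(\mathbb X)$, let $\mathbf q_j$ act as $q_j$ on $\psi$ and as its transpose on $\bar\psi$. Let $\mathbf G_j$ be the antisymmetric covariance matrix of $\mu_{G_j}$. Then
$$\mathbf G_j=\mathbf q_j\Gamma_j\mathbf q_j^T,\qquad\|\Gamma_j\|\le\gamma.\tag{3.11}$$

The following lemma replaces the decomposition into sectors. Splitting coordinates into classes in order to lower an operator norm is an idea from the paving problem; see [BT].

**Lemma 3.3 (Paving).** *Let $0\le i<j\le J$ and $r=(\ell_j/\ell_i)^2$. There are real functions $\phi_\alpha,\chi_\alpha$ on $\mathbb T$, $1\le\alpha\le r$, such that $\sum_\alpha\phi_\alpha=1$, such that $\chi_\alpha=1$ within distance $\ell_i$ of $\operatorname{supp}\phi_\alpha$, and such that*
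$$\|q_i^{-1}f\,q_j\|\le Cs\,r^{-1/4}\le1\qquad\text{for }f=\phi_\alpha\text{ and }f=\chi_\alpha.$$

*Proof.* Write $\ell=\ell_i$, and take $L'=\ell_J$ in Lemma 3.2. Partition $\mathbb T'$ into cubes $\Delta$ of side $\ell$; they contain the whole time circle if $N<\ell$. Let $\Delta^*$ be the $4\ell$-neighbourhood of $\Delta$. Give each cube one of $r$ colours, independently and uniformly, and set
$$X_\alpha=\sum_{\Delta\text{ of colour }\alpha}q_j1_{\Delta^*}q_j.$$
Since $q_j^2\le\ell_j^{-1}|E_j|^{-2}$, each term has norm at most $\lambda=Cs\ell^2/\ell_j$. Since $q_j^2\le\ell_j$, also $\|\mathbb EX_\alpha\|\le C\ell_j/r\le\lambda$.

We use the matrix Chernoff inequality [Tro, Theorem 1.1]. If independent positive $d\times d$ matrices have norms at most $\lambda$, and the mean of their sum has norm at most $\lambda$, then the sum has norm at least $u\lambda$ with probability at most $d(e/u)^u$, for $u\ge e$. Take $u=s$. Since $r|\mathbb T'|\le2^{Cs}$, some colouring has $\|X_\alpha\|\le s\lambda$ for all $\alpha$.

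Let $Y_\alpha$ and $Y_\alpha^*$ be the unions of the $\Delta$ and of the $\Delta^*$ of colour $\alpha$. Then
$$\|1_{Y^*_\alpha}q_j\|\le Cs\,\ell\,\ell_j^{-1/2}.\tag{3.12}$$
Extend the colouring periodically to $\mathbb T$. In the Bloch sector of quasi-momentum $k'$, with $|k'|\le\pi/L'$, the multiplier becomes $q_j(\omega,k+k')$. This is at most $Cq_j(\omega,k)$, because $E_j$ is Lipschitz and $L'\ge\ell_j$. So (3.12) also holds on $\mathbb T$.

Let $\phi_\alpha$ be the average of $1_{Y_\alpha}$ over translations of length at most $\ell$. Let $\chi_\alpha$ be 1 within distance $2\ell$ of $Y_\alpha$, and decrease linearly to 0 at distance $3\ell$. Both have Lipschitz constant at most $C/\ell$. Since $E_i$ has range $\ell$, either function $f$ satisfies
$$E_if q_j=[E_i,f]\,1_{Y_\alpha^*}q_j+fq_j(E_i-E_j)+fE_jq_j.$$
Here $\|[E_i,f]\|\le C/\ell$, $\|E_i-E_j\|\le1/\ell$ and $\|E_jq_j\|\le\ell_j^{-1/2}$. Therefore
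$$\|q_i^{-1}fq_j\|\le\ell^{-1/2}\|fq_j\|+\ell^{1/2}\|E_ifq_j\|\le Cs\,(\ell/\ell_j)^{1/2}.$$
This is at most 1 because $\ell_j/\ell\ge s^3$. ∎

By complex conjugation, the same bound holds for $\mathbf q_i^{-1}f\mathbf q_j$.

### 3.3. A norm for kernels

Let $\theta(g)$ be the fermionic creation operator of a vector $g$, and write $\theta_y=\theta(\delta_y)$ on the Fock space of $\ell^2(\mathbb X)$. The arguments of a kernel $w(y_0;y_1,\dots,y_n)$ are its *legs*, and $y_0$ is its *root*. Let $\mathsf N(w)$ be the smallest constant such that
$$\Big\|\sum w(y_0;y_1,\dots,y_n)\,B_{y_0}\otimes\theta_{y_1}\otimes\dots\otimes\theta_{y_n}\Big\|\le\mathsf N(w)\,\Big\|\sum_yB_y\otimes\theta_y\Big\|$$
for all families of matrices $B_y$. This is a completely bounded norm in the sense of operator space theory [Pis].

To *dress* a leg with a matrix $u$ means to replace $w(\dots,y,\dots)$ by $\sum_{y'}w(\dots,y',\dots)\,u(y',y)$.

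**Lemma 3.4.**

*(a) Identify the root of $w'$ with a non-root leg of $w$, and sum over it. The resulting kernel has norm at most $\mathsf N(w)\mathsf N(w')$.*

*(b) Dressing a leg with $u$ multiplies the norm by at most $\|u\|$.*

*(c) The regular kernels satisfy $\mathsf N(w_n)\le4\|w_n\|_{1,\infty}$, whichever leg is the root.*

*(d) If $u_1,\dots,u_n$ are isometries from $\ell^2(\mathbb X)$ into a common Hilbert space, then*
$$\Big\|\sum w(y_1,\dots,y_n)\,\theta(u_1\delta_{y_1})\cdots\theta(u_n\delta_{y_n})\Big\|\le n^{n/2}\Big\|\sum w(y_1,\dots,y_n)\,\theta_{y_1}\otimes\dots\otimes\theta_{y_n}\Big\|.$$

*Proof.* (a) Apply the definition for $w'$, absorbing the other tensor factors into the matrices $B_y$. Then apply it for $w$.

(b) A unitary $u$, seen as a kernel with two legs, has norm 1 because it is implemented by a unitary on Fock space. Every contraction is the average of two unitaries. Now use (a).

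(c) First consider the kernel that equals 1 when all $n$ arguments coincide, and 0 otherwise. It maps $\theta_y$ to $\theta_y^{\otimes m}$, with $m=n-1$ odd. In the Jordan–Wigner representation,
$$\theta_y^{\otimes m}=\Big(\prod_{y'<y}(\sigma^z_{y'})^{\otimes m}\Big)(\sigma^+_y)^{\otimes m}.$$
On the span of $|0\cdots0\rangle$ and $|1\cdots1\rangle$ in $(\mathbb C^2)^{\otimes m}$, the operators $(\sigma^z)^{\otimes m}$ and $(\sigma^+)^{\otimes m}$ act as $\sigma^z$ and $\sigma^+$. Every other basis vector is an eigenvector of the first, and is annihilated by the second and by its adjoint. So the family $(\theta_y^{\otimes m})$ is a direct sum of families $(\pm1_S(y)\theta_y)$ on Fock spaces of subsets $S\subset\mathbb X$. By (b), this kernel has norm at most 1.

Now split $w_n$ according to the internal indices of its legs and their displacements from the root. Each piece has constant modulus on its support, by translation invariance. It is that modulus times the previous kernel dressed with contractions. The root has four internal indices, so the moduli add up to at most $4\|w_n\|_{1,\infty}$.

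(d) If $u$ is a contraction, the substitution $\theta(g)\mapsto\theta(ug)$ does not increase the norm of a polynomial in creation operators. Indeed, $u$ is an isometry followed by a projection. The isometry preserves the norm, and the projection compresses to the vacuum of the discarded modes.

Apply this to the contraction $n^{-1/2}(u_1,\dots,u_n)$, defined on $n$ orthogonal copies of $\ell^2(\mathbb X)$. A product of one creation operator from each copy equals $\theta_{y_1}\otimes\dots\otimes\theta_{y_n}$ times a fixed product of parity operators. ∎

Suppose that some legs of $w$ are declared *open*. We write $\mathsf N_j(w)$ for the norm of $w$ after its open legs are dressed with $\mathbf q_j$.

**Lemma 3.5 (Power counting).** *Let $0\le i<j\le J$. Then $\mathsf N_j(w)\le Cs^4\,\mathsf N_i(w)$ in each of the following cases:*

*(1) there are at least four open legs, and $w$ vanishes unless they are within distance $\ell_i$ of one another;*

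*(2) $w$ vanishes unless all open legs are within distance $\ell_i$ of a fixed point $x$.*

*Proof.* In case (1), multiply one open leg by $\phi_\alpha$ and the others by $\chi_\alpha$. Summing over $\alpha$ gives back $w$. On each open leg write $f\mathbf q_j=\mathbf q_i(\mathbf q_i^{-1}f\mathbf q_j)$. Lemmas 3.3 and 3.4(b) give
$$\mathsf N_j(w)\le r\,(Cs\,r^{-1/4})^4\,\mathsf N_i(w).$$
In case (2), choose $\alpha$ with $\phi_\alpha(x)\ne0$ and multiply all open legs by $\chi_\alpha$. This does not change $w$, and it gives $\mathsf N_j(w)\le\mathsf N_i(w)$. ∎

### 3.4. Trees

We use the Brydges–Battle–Federbush formula in the form of [SW, Theorem 3]. For even polynomials $F_1,\dots,F_m$, their truncated expectation under convolution with $\mu_G$ is
$$\sum_T\int dP_T(S)\ \mu_{S\otimes G}*\Big[\prod_{\{v,v'\}\in T}\Delta_{vv'}\prod_vF_v(\psi^v)\Big]_{\psi^1=\dots=\psi^m=\psi}.\tag{3.13}$$
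The sum is over trees on $\{1,\dots,m\}$. The operator $\Delta_{vv'}$ contracts one field of $F_v$ with one field of $F_{v'}$ by $\mathbf G$. The measure $P_T$ is a probability measure on real positive semidefinite matrices with unit diagonal. The copies $\psi^v$ are identified after the convolution.

We define effective interactions by
$$\exp\big(W_j+\bar\psi\Sigma_j\psi\big)=\mu_{G_j}*\exp W_{j-1},\qquad1\le j\le J+1,\tag{3.14}$$
where $\Sigma_J=\Sigma_{J+1}=0$ and the other $\Sigma_j$ are specified below. Iterating (3.13) produces the following objects.

A *diagram* $\mathcal T$ at step $j$ has vertices $1,\dots,m$. Each vertex $v$ carries a regular or exceptional kernel with $n_v$ legs. Some legs are paired into *lines*, which form a tree on the vertices. Every other leg is either a *leaf* or *external*. Each line and each leaf has a *scale* in $\{1,\dots,j\}$. The *size* of the diagram is $|\mathcal T|=\sum_vn_v$.

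The *value* $\operatorname{Val}(\mathcal T)$ is, up to an overall sign, the sum over all leg variables of the product of

- the kernels of the vertices,
- a factor $\mathbf G_i(y,y')$ for each line of scale $i$,
- a factor $\psi_y$ for each external leg,
- the Gaussian expectation of the product of the leaves.

Leaves of different scales are independent. Two leaves of scale $i$ at vertices $v,v'$ have covariance $S^{(i)}_{vv'}\mathbf G_i(y,y')$. The matrix $S^{(i)}$ is assembled blockwise from the matrices in (3.13), so it is positive semidefinite with unit diagonal.

An *$i$-component* is a connected component of the graph formed by the vertices and the lines of scale at most $i$. Its *open* legs are those that are external or have scale larger than $i$. We keep only diagrams in which every component has an even number of open legs, since the others vanish. For $i<J$, an $i$-component is a *biped* if it has exactly two open legs, only regular vertices, and size at most $s$.

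At each step we put the bipeds into $\bar\psi\Sigma_j\psi$ and all other diagrams into $W_j$. By induction on $j$, partitioning the vertices into $(j-1)$-components,
$$W_j+\bar\psi\Sigma_j\psi=\sum_{m\ge1}\frac1{m!}\sum_{\mathcal T}\int dP_{\mathcal T}\,\operatorname{Val}(\mathcal T)\tag{3.15}$$
as formal power series in the kernels. The sum is over diagrams at step $j$ in which no $i$-component with $i<j$ is a biped. The measure $P_{\mathcal T}$ is a probability measure on the matrices $S^{(i)}$.

We shall also use a geometric fact. Take regular vertices of total size at most $s$, connected by lines of scale at most $i\le J$, together with any further lines of scale at most $i$ attached to them. Their product vanishes unless all the variables lie in a set of diameter at most
$$s\cdot as+s\cdot2asM^i\le\ell_i/2.\tag{3.16}$$

**Proposition 3.6 (Bound on a diagram).** *Let $\mathcal T$ occur in (3.15).*

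*(a) After the substitution $\psi=\mathbf q_j\theta$, the operator norm of $\operatorname{Val}(\mathcal T)$ is at most $|\mathbb X|\,s^{-4|\mathcal T|}$. If the kernel of one exceptional vertex is replaced by any kernel $w$ with the same number $n$ of legs, this holds with $\rho^n\sum|w|$ in place of $|\mathbb X|$.*

*(b) If $\mathcal T$ is a biped, with value $\sum X(y,y')\psi_y\psi_{y'}$, then $\|\mathbf q_j^TX\mathbf q_j\|\le s^{-4|\mathcal T|}$.*

*Proof.* **Step 1: leaves as creation operators.** Write $S^{(i)}_{vv'}=b^{i}_v\cdot b^{i}_{v'}$ with real unit vectors. On $\mathcal K=\bigoplus_i\mathbb C^m\otimes\ell^2(\mathbb X)$, consider the antisymmetric bilinear form $\bigoplus_i1\otimes\Gamma_i/(2\gamma)$. It has norm at most $\frac12$.

In a suitable orthonormal basis, this form pairs the vectors $2l-1$ and $2l$ with values $\sin\alpha_l\cos\alpha_l\in[0,\frac12]$, and vanishes otherwise. Its Gaussian expectation is therefore the expectation of creation operators in the even unit vector
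$$\Omega=\prod_l(\cos\alpha_l+\sin\alpha_l\,\theta_{2l-1}\theta_{2l})\,|0\rangle.$$

Replace a leaf of scale $i$ at vertex $v$, with variable $y$, by
$$\sqrt{2\gamma}\sum_{y'}\mathbf q_i(y,y')\,\theta(b_v^{i}\otimes\delta_{y'}),$$
acting in the $i$-th summand of $\mathcal K$. Let the external legs act in one more copy of $\ell^2(\mathbb X)$. The diagram becomes a polynomial $\mathcal P$ in creation operators. By (3.11), $\operatorname{Val}(\mathcal T)$ is the compression of $\mathcal P$ to $\Omega$. It suffices to bound $\|\mathcal P\|$.

**Step 2: cutting the tree.** Choose a root vertex; for the second statement of (a), take the modified vertex. We *pin* the root, all exceptional vertices, and both ends of every line of scale $J+1$.

Then go through the remaining vertices from the extremities towards the root. Pin a vertex if it and the descendants joined to it through unpinned vertices have more than $s$ legs in total. The sets of legs responsible for different pins are disjoint, so this adds at most $|\mathcal T|/s$ pins. The unpinned vertices form subtrees, which we call *pieces*. Each piece is regular and has size at most $s$.

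Fix the variables of all legs of pinned vertices. The corresponding term of $\mathcal P$ factorizes, up to a sign. By (3.10) and (3.11), an unpaired leg of a pinned vertex has norm at most $\sqrt{2\gamma}$, and a line of scale at most $J$ between pinned vertices has modulus at most $\gamma$. There remains one operator for each piece.

**Step 3: one piece.** Assign the scale $\min(j,J)$ to external legs and to leaves of scale $J+1$. A leg joined to a pinned vertex is called an *anchor*. If its line has scale $i$ and ends at the fixed variable $y^*$, we keep the leg and dress it with
$$\mathbf G_i1_{\{y^*\}}=\mathbf q_i\cdot\Gamma_i\mathbf q_i^T1_{\{y^*\}}.$$
This freezes its variable at $y^*$, and the second factor has norm at most $\gamma$. An unpaired leg of scale $i$ is dressed with $\mathbf q_i$.

For an $i$-component $\mathcal C$ of the piece, let $w_{\mathcal C}$ be the kernel obtained by summing over its internal lines and dressing its anchors and unpaired legs of scale at most $i$. The legs of larger scale are open. The root is the leg that points towards the root vertex.

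Suppose that $i=0$, or that $\mathcal C$ has a leg of scale exactly $i$. We claim that
$$\mathsf N_i(w_{\mathcal C})\le(Cs^4)^{n'}\gamma^{n''}\prod_{v\in\mathcal C}4M^{n_v/2}\|w_{n_v}\|_{1,\infty}.\tag{3.17}$$
Here $n'$ counts the legs of scale at most $i$ at the vertices of $\mathcal C$, and $n''$ counts its lines and anchors of scale at most $i$.

For $i=0$ this follows from Lemma 3.4(b),(c) and $\|q_0\|\le M^{1/2}$. Let $i\ge1$, and let $\mathcal C'$ be an $(i-1)$-component inside $\mathcal C$. It has a leg of scale $i$. Let $i'$ be the largest scale less than $i$ among its legs, or 0 if there is none. By induction, (3.17) holds for $\mathcal C'$ at level $i'$. There are two possibilities.

- $\mathcal C'$ has an anchor of scale at most $i'$. By (3.16), case (2) of Lemma 3.5 applies.
- $\mathcal C'$ has no such anchor. Then it is an $i'$-component of the whole diagram. Its number of open legs is even and nonzero. It is not two, because $i'<\min(j,J)$ and $\mathcal C'$ cannot be a biped. By (3.16), case (1) applies.

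Either way, $\mathsf N_i(w_{\mathcal C'})\le Cs^4\,\mathsf N_{i'}(w_{\mathcal C'})$. We charge this factor to a leg of scale $i$ of $\mathcal C'$. Now join the components $\mathcal C'$ by the lines of scale $i$, and complete the dressing of the anchors of scale $i$. By (3.11) and Lemma 3.4(a),(b), each line or anchor costs $\gamma$. This proves (3.17).

At the largest scale present, the whole piece is one component without open legs, and its root is an anchor. Take $B_y=\delta_{y,y^*}$ in the definition of $\mathsf N$. The frozen legs give tensor factors of norm 1. By Lemma 3.4(d), the operator of the piece is bounded by the right side of (3.17), times $\sqrt{2\gamma s}$ for each unpaired leg.

Each line is shared by two legs. Apart from the norms of the kernels, Steps 2 and 3 therefore cost at most
$$C\,M^{1/2}\,s^4\sqrt{\gamma s}\le Cs^{21/2}$$
per leg of $\mathcal T$.

**Step 4: summing over the pinned vertices.** We sum from the extremities towards the root. Let $v$ be a pinned vertex other than the root, and let $y$ be the variable of its leg pointing to the root. The sum over its other variables gives the $\|\cdot\|_{1,\infty}$ norm of its kernel.

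If the line at $y$ has scale $J+1$, the sum over $y$ gives at most $Q^{-2}$, by (3.9). Otherwise (3.16) confines $y$ within distance $\ell_J$ of a given leg of the nearest pinned ancestor, and there are at most $Q$ choices.

The factor $Q$ is cancelled by (3.3) for an exceptional vertex, and by (3.9) for an end of a line of scale $J+1$. The other pins cost at most $Q^{|\mathcal T|/s}=C^{|\mathcal T|}$ together. The root contributes $\sum|w|\le|\mathbb X|\,\|w\|_{1,\infty}$. The total is at most
$$|\mathbb X|\,(Cs^{21/2}/\rho)^{|\mathcal T|}\le|\mathbb X|\,s^{-4|\mathcal T|},$$
and both statements of (a) follow.

For (b), treat the whole diagram as one piece, with no pinned vertex. Take one external leg as the root. At the last level, dress the two external legs with $\mathbf q_jg\,\delta_{y^*}^T$ and $\mathbf q_jg'\delta_{y^*}^T$, where $g,g'$ are unit vectors and $y^*$ is arbitrary. Steps 1 and 3 bound $|g^T\mathbf q_j^TX\mathbf q_jg'|$ by $s^{-4|\mathcal T|}$. ∎

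### 3.5. Proof of Proposition 2.2

Fix the kernels of $m\ge2$ vertices. By Cayley's formula, the number of ways to choose the lines is at most
$$\sum_{d_1,\dots,d_m\ge1}\frac{(m-2)!}{\prod_v(d_v-1)!}\prod_v\frac{n_v!}{(n_v-d_v)!}\le m!\,4^{|\mathcal T|}.$$
Each leg is external or has one of $J+1$ scales. So there are at most $m!\,s^{|\mathcal T|}$ diagrams with these kernels, also when $m=1$.

By Proposition 3.6(a), the series (3.15) is dominated by
$$|\mathbb X|\sum_{m\ge1}\Big(2\sum_{n\ge2}s^{-3n}\Big)^m<\infty.$$
Multiply all kernels by a parameter $z$ with $|z|\le1$, keeping the covariances fixed. Both sides of (3.14) are then convergent power series with the same coefficients. So (3.14) holds at $z=1$.

We now close the induction. For $j<J$, define
$$E_{j+1}=E_j-D_{j+1}\Sigma_j.$$

*Reality.* Discard the exceptional kernels and replace $w_n$ by $z^nw_n$. The coefficient of $z^n$ in (3.15) is then the sum of the regular diagrams of size $n$. By (3.14) and induction it is symmetric. The form $\bar\psi\Sigma_j\psi$ is the sum of the quadratic parts of these coefficients for $n\le s$. Hence $\Sigma_j$ is a real multiplier, and it does not depend on $P$.

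*Range.* By (3.16), $D_{j+1}\Sigma_j$ has range $2asM^j+\ell_j/2\le\ell_j$.

*Norm.* Regular kernels have at least four legs, so Proposition 3.6(b) gives
$$q_j^2\,|\Sigma_j|\le2\sum_{m\ge1}\Big(\sum_{n\ge4}s^{-3n}\Big)^m\le Cs^{-12}.$$
With (3.8),
$$|D_{j+1}\Sigma_j|\le\frac{Cs^{-12}}{\ell_j}\cdot\frac{1+\ell_j^2|E_j|^2}{1+M^{2j}|E_j|^2}\le\frac{Cs^{-12}M^2}{\ell_j}\le\frac{s^{-2}}{\ell_j}.$$
This proves (3.5) for $i=j$.

Finally we perform the integral (3.2). We use the Gaussian identity
$$\int d\mu_G\,e^{\bar\psi\Sigma\psi}F=\det(1-G\Sigma)\int d\mu_{G/(1-G\Sigma)}\,F.$$
For $G=D_{j+1}/E_j$ we have $1-G\Sigma_j=E_{j+1}/E_j$, which is invertible by Lemma 3.2. With (3.7) and (3.14), we get for $j<J$
$$\det E_j\int d\mu_{D_j/E_j}\,e^{W_{j-1}}=\det E_{j+1}\int d\mu_{D_{j+1}/E_{j+1}}\,e^{W_j}.$$
Since $D_J/E_J=G_J+G_{J+1}$,
$$Z=\det E_J\ \exp\big(W_*+W_{J+1}(0)\big)\ne0.$$

Replace $P$ by $P+uO$. At $u=0$ we have $\partial_u\log Z=-\operatorname{Tr}Oe^{-\beta'H-P}/Z$. The multiplier $E_J$ does not depend on $u$. In (3.15) the derivative falls on one of at most $m$ exceptional kernels. The second statement of Proposition 3.6(a), together with (3.4), gives
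$$|\partial_u\log Z|\le CN\,e^{b|A|}\|O\|\le C2^s\,e^{b|A|}\|O\|.$$
The constants $b,\delta,L_0$ and $C_\beta$ can be taken the same for all $\beta'\le\beta$. ∎

## 4. The Hubbard model

The Hamiltonian is
$$H=-t\sum_{\langle x,y\rangle,\sigma}c^\dagger_{x\sigma}c_{y\sigma}+U\sum_xn_{x\uparrow}n_{x\downarrow}-\mu\sum_x(n_{x\uparrow}+n_{x\downarrow}),$$
where $t>0$ and the first sum is over ordered pairs of nearest neighbours. Theorem 3.1 of [Uel1] gives $\epsilon\in(0,1)$, depending only on $\nu$, such that the free energy is analytic in $\mathcal D_1=\{\beta t<\epsilon\}$ for all $U$ and $\mu$. It also gives a domain $\mathcal D_2$ in the Mott regime. We add a third domain.

**Theorem 4.1 (Analyticity in the Hubbard model).** *Let $\nu\ge1$ and $m\in\mathbb R\setminus\{-2\nu,-2\nu+4,\dots,2\nu\}$. There is $c_0=c_0(\nu,m)>0$ such that, for $\mu=mt$ and for $\mu=mt+U/2$, statements (i)–(v) of Theorem 2.1 hold in*
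$$\mathcal D_3=\big\{\,|U|\log^{60}(2+\beta t)<c_0t\,\big\}.$$
*Consequently, for these $\mu$ and every real $U\ne0$, the free energy is analytic when*
$$\beta t<\frac\epsilon2\exp\Big(\frac12\Big(\frac{c_0t}{|U|}\Big)^{1/60}\Big).\tag{4.1}$$

Remark: for $\nu=3$ the excluded values are $m=\pm2,\pm6$, so the half-filled model $\mu=U/2$ is covered, for both signs of $U$. At weak coupling, exponential clustering rules out magnetic and superconducting long-range order above a temperature of order $t\exp\big(-(c_0t/|U|)^{1/60}\big)$. This is smaller than $t$ times any power of $|U|/t$. Mean-field theory suggests that the exponent $1/60$ can be replaced by 1, and in general by nothing larger. Proving this, and treating the excluded values of $m$, remain open.

*Proof of Theorem 4.1, domain $\mathcal D_3$.* By scaling we may take $t=1$. Let $e(k)=-2\sum_l\cos k_l-m$. Its gradient vanishes only when every $k_l$ is 0 or $\pi$, so (2.1) holds for the stated values of $m$. Apply Theorem 2.1 with $p=2$. Take $V_x=n_{x\uparrow}n_{x\downarrow}$ when $\mu=mt$, and $V_x=n_{x\uparrow}n_{x\downarrow}-\frac12(n_{x\uparrow}+n_{x\downarrow})$ when $\mu=mt+U/2$. ∎

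*Proof of Theorem 4.1, condition (4.1).* If $\beta t<\epsilon$, we are in $\mathcal D_1$. Otherwise $x=2\beta t/\epsilon\ge2$, and $2+\beta t\le x^2$. Then (4.1) gives $\log(2+\beta t)\le2\log x<(c_0t/|U|)^{1/60}$, so we are in $\mathcal D_3$. ∎
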